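\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\eps}{\varepsilon}
\newcommand{\rd}{\partial}
\newcommand{\nb}{\nabla}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\dd}{\mathfrak d}
\newcommand{\one}{\mathbf 1}

\begin{document}
\title{Anomalous dissipation for some smooth unforced flows in $\HH^2\times\R^2$ and in $\R^d$}
\author{Claude}
\date{Autonomous unpublished manuscript}
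\maketitle

\begin{abstract}
We consider the Navier--Stokes equations without force and without boundary, with a smooth initial datum that does not depend on the viscosity. On the four-dimensional symmetric space $\HH^2\times\R^2$ we find a datum for which a fixed fraction of the energy is dissipated, however small the viscosity is. The loss takes place within a time $O(\nu^{1/5})$, at the blow-up time of the Euler solution. The same phenomenon occurs in $\R^d$ for $d\ge 11$. The flows have no swirl, and their vorticity is initially compactly supported and of one sign.
\end{abstract}

\section{Introduction}

\subsection{Bi-rotational flows without swirl}

Let $\mathcal M=\Sigma\times\R^2$, where $\Sigma$ is the hyperbolic space $\HH^{m+1}$ or the Euclidean space $\R^{m+1}$. We study the limit $\nu\to0$ in
\begin{equation}\label{NS}
\rd_tu+\nb_uu+\nb\pi=-\nu\curl^*\curl u,\qquad \dv u=0,\qquad u(0)=u_0 .
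\end{equation}
Here $\curl u$ is the vorticity two-form. The viscous term is thus the Hodge Laplacian, which is $\nu\Delta u$ in the flat case. Energy is dissipated at the rate $\nu\|\curl u\|_{L^2}^2$.

Let $r$ and $s$ be the distances to the origin in $\Sigma$ and in $\R^2$. A flow is \emph{bi-rotational without swirl} if $u=u^r(r,s)e_r+u^s(r,s)e_s$. Let $b(r)$ be a constant multiple of $\sinh^mr$ or of $r^m$, according to the choice of $\Sigma$. The scalar vorticity $\omega=\rd_ru^s-\rd_su^r$ solves
\begin{equation}\label{vort}
\rd_t\omega+\nb\cdot(u\omega)=\nu\nb\cdot\big((bs)^{-1}\nb(bs\omega)\big),\qquad \nb=(\rd_r,\rd_s).
\end{equation}
Any constant multiple $\xi$ of the relative vorticity $\omega/(bs)$ solves
\begin{equation}\label{xi}
\rd_t\xi+u\cdot\nb\xi=\nu\Big(\rd_r^2+\rd_s^2+\frac3s\rd_s+\frac{3b'}b\rd_r+\frac{2b''}b\Big)\xi .
\end{equation}

\subsection{Main results}

Call $u_0$ \emph{admissible} if it is divergence free, belongs to every $H^k(\mathcal M)$, is bi-rotational without swirl, and has compactly supported scalar vorticity $\omega_0\ge0$. We write $u^0$ for the Euler solution, and $u^\nu$ for any Leray--Hopf solution of \eqref{NS}. No symmetry is imposed on $u^\nu$.

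\begin{thm}\label{thm1}
Let $\mathcal M=\HH^n\times\R^2$ with $n\ge2$. There are an admissible $u_0\neq0$ and constants $T_*,c,C>0$ with the following properties. The solution $u^0$ is smooth on $[0,T_*)$, and $\|u^0(t)\|_{L^\infty}\ge c(T_*-t)^{-1}$. There are times $t_\nu\to T_*$ such that, for all sufficiently small $\nu>0$,
\begin{equation}\label{main}
\nu\int_{t_\nu-C\nu^{\gamma}}^{t_\nu}\|\curl u^\nu\|_{L^2}^2\,dt\ \ge\ c\,\|u_0\|_{L^2}^2,\qquad \gamma=\frac15 .
\end{equation}
In particular, $\nu\int_0^T\|\curl u^\nu\|^2_{L^2}dt$ tends to zero if $T<T_*$, and has a positive lower limit if $T>T_*$.
\end{thm}

\begin{thm}\label{thm2}
Let $\mathcal M=\R^d$ with $d\ge11$. Then the same conclusions hold, with
\[
\|u^0(t)\|_{L^\infty}\ge c(T_*-t)^{-\frac{d-3}{d-10}}\qquad\text{and}\qquad\gamma=\frac{d-10}{5d-8}.
\]
\end{thm}

\begin{rmk}
The region where the energy is dissipated moves to infinity as $\nu\to0$. In Theorem \ref{thm1} it lies at distance about $\log(1/\nu)$ from the origin and has thickness about $\nu^{3/5}$. We obtain nothing on $\R^3$ or on compact manifolds, and we do not claim stability under perturbation of $u_0$.
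\end{rmk}

\subsection{Discussion}

\textbf{Regularity without swirl.} Choi, Jeong and Lim \cite{CJL} proved global regularity for axisymmetric Euler flows with bounded relative vorticity in $\R^4$, and for one-signed vorticity when $d\le7$. The one-signed result holds in every dimension \cite{Lim}, and no sign is needed when $d\le6$ \cite{LJ,SWZ}. The bi-rotational class, which goes back to \cite{KY}, is also globally regular for $d\le6$ \cite{EL}. Blow-up without swirl is known for data of low regularity \cite{SWZZ,Yang}. Our theorems show that neither dimension four nor a sign gives regularity once the geometry is changed. They do not concern the axisymmetric class itself.

\medskip\noindent\textbf{The zeroth law.} The persistence of dissipation as $\nu\to0$ is the zeroth law of turbulence. Rigorous examples use forces that depend on $\nu$ \cite{BD,BCCDS,JS,CP}, or data that depend on $\nu$ \cite{LYZ}. With a fixed smooth datum and no force, the Euler solution has to blow up. Blow-up from smooth data in $\R^3$ has recently been announced \cite{OAI}, but blow-up alone is not enough: a definite amount of energy must reach the viscous scale. We know of no published example in this setting.

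\medskip\noindent\textbf{An eroding Hill vortex.} Near $s=0$ and at small scales, \eqref{vort} describes a three-dimensional axisymmetric flow with axis $e_r$. Place there a Hill vortex of radius $a$, centered at $r=R$, and write $b=b(R)$. Its speed is of order $ba^2$ and its energy is of order $b^3a^7$. If it keeps its energy, then
\[
a\sim b^{-3/7},\qquad dR/dt\sim b^{1/7}.
\]
So $R$ becomes infinite in finite time when $b$ grows exponentially, or when $b=R^m$ with $m>7$. The volume $ba^3$ tends to zero, so the vortex must shed a tail. This is the erosion mechanism of Childress, Gilbert and Valiant \cite{CGV}. The closest earlier work is that of del Pino, Juneman, Musso and Wei \cite{dP}, who realized it for Euler patches in $\R^3$, in infinite time, near a Sadovskii dipole. Modulation by two moments, an outflow corrector and weighted linear decay all appear there.

\medskip\noindent\textbf{Ideas of the proof.} The vortex has to be followed for a number of turnovers that is a power of $1/\nu$. The difficulty is that erosion is unstable: a bubble of irrotational fluid in the core keeps its volume while the vortex shrinks. Proposition \ref{key1} gives a Lyapunov functional which bounds this instability by $b^{1/3}$. Proposition \ref{key2} shows that no such fluid enters while viscosity is very weak. From then on, $b^{1/3}$ is too slow to matter before the viscous scale is reached. The linearization at Hill's vortex is due to Moffatt and Moore \cite{MM}, and the use of energy and impulse follows the orbital stability theory, see \cite{Choi}.

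\section{Proofs}

We use four standard facts: local well-posedness in $H^k$, continuation while the vorticity is bounded, convergence $u^\nu\to u^0$ in $H^k$ on compact subintervals of the Euler lifespan, and weak--strong uniqueness (see \cite{Kato,BKM}). Their proofs use energy estimates and local elliptic estimates, and apply on $\HH^n\times\R^2$, where the Leray projection commutes with the Hodge Laplacian. It therefore suffices to study the smooth symmetric solution, for $\nu\ge0$.

Put $\vartheta=0$ in the hyperbolic case and $\vartheta=1/m$, $m=d-3\ge8$, in the flat case. In both cases $\vartheta<1/7$. We normalize $b(R_0)=1$, where $R_0=1$ in the flat case and $R_0\ge4$ is fixed in Lemma \ref{confine} in the hyperbolic case. Implicit constants depend only on $\mathcal M$, unless indicated.

\subsection{Stream function}

A function of $(x,s)$ will be regarded as a rotationally symmetric function either on $\R\times\R^4$, with measure $dX=s^3dx\,ds$, or on $\R\times\R^2$, with measure $d\sigma=s\,dx\,ds$. Let $G=c|X-X'|^{-3}$ be the kernel of $(-\Delta)^{-1}$ on $\R^5$, and set
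\[
\phi[f]=G*f,\qquad v[f]=(2\phi+s\phi_s,\,-s\phi_x),\qquad E[f]=\tfrac12\int f\phi[f]\,dX .
\]
Then $v[f]$ is the three-dimensional velocity with azimuthal vorticity $sf$. Let $\dd$ be the distance in the $(x,s)$ half-plane. Averaging over rotations shows that the kernel $k_v$ of $v$ with respect to $dX'$ satisfies
\begin{equation}\label{ker}
|k_v|+\dd\,|\nb k_v|\lesssim \dd^{-1}(\dd+s')^{-2}.
\end{equation}
Suppose $|f|\le1$ and $I=\int|f|dX$. Splitting the integrals at an optimal distance, as in \cite{FS}, gives
\begin{equation}\label{FS}
|\phi|\lesssim I^{2/5},\qquad|\nb\phi|\lesssim I^{1/5},\qquad |v|\lesssim\min\{I^{2/5},(I/s)^{1/2}\}.
\end{equation}

On $\mathcal M$, let $\ell=b/b'$ and $\bar b=\int_0^rb$. We have $0\le\ell'\le1$ and $\bar b\simeq b\ell$, and $\ell\simeq b^\vartheta$ away from $r=0$. The stream function $\psi=bs^2\Phi$ satisfies
\[
u^r=2\Phi+s\Phi_s,\qquad u^s=-s(\Phi_r+\Phi/\ell),\qquad\Big(-\Delta_{\R^5}+\frac{1+2\ell'}{4\ell^2}\Big)(b^{1/2}\Phi)=b^{1/2}\frac\omega s .
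\]
Let $\cG$ be the Dirichlet Green function of this operator in $\{r>0\}$. For a small constant $c_0$, call a pair $(X,X')$ \emph{near} if $|X-X'|\le c_0\min\{\ell(r),\ell(r')\}$, and \emph{far} otherwise. Finally, let $P=\iint\bar b\,s^2\omega\,dr\,ds$.

\begin{lem}\label{green}
Let $j=0,1$ and $\omega\ge0$. For near pairs, $\cG\ge G/2$ and $|\nb^j(\cG-G)|\lesssim\ell^{-2}|X-X'|^{-1-j}$. The far pairs contribute $O\big(P/(\bar b\,\ell^{3+j})\big)$ to $\nb^j\Phi$. Moreover $|dP/dt|\lesssim\|u\|_{L^2}^2$.
\end{lem}

\begin{proof}
We have $0\le\cG\le G$. In a ball of radius $\ell/2$, the difference $G-\cG$ has Laplacian $O(\ell^{-2}G)$ and boundary values $O(\ell^{-3})$. This gives the first claim. The function $\mathfrak h=b^{-1/2}\bar b$ is a positive solution of the homogeneous equation. By the maximum principle and interior estimates, $|\nb^j\cG|\lesssim\ell(r)^{-3-j}\mathfrak h(r')/\mathfrak h(r)$ for far pairs, which gives the second claim. The viscous term of \eqref{vort} vanishes when tested with $\bar bs^2$, and integration by parts leaves
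\[
\frac{dP}{dt}=\iint\big[2(b-\bar b/\ell)(u^r)^2-b(u^s)^2\big]s\,dr\,ds.\qedhere
\]
\end{proof}

\subsection{Hill's vortex}

Write $\rho=|X|$, $\mu=x/\rho$ and $p=1+\mu$. Hill's vortex is $\xi_H=15\cdot\one_{\rho<1}$. Its potential is $\phi_H=(5-3\rho^2)/2$ inside the ball and $\phi_H=\rho^{-3}$ outside. It travels with speed $2$, and $\int\xi_HdX=4$, $E[\xi_H]=20/7$. The relative velocity $W_H=v[\xi_H]-2e_x$ has stream function $\Psi=s^2(\phi_H-1)$. For a vector field $W$ we put $W^\rho=W\cdot\nb\rho$ and $W^\mu=W\cdot\nb\mu$. On the unit sphere,
\begin{equation}\label{WH}
W_H^\rho=0,\qquad\rd_\rho W_H^\rho=-6\mu,\qquad W_H^\mu=-3(1-\mu^2).
\end{equation}

Let $\cH_0=L^2((1-\mu^2)d\mu)$ and $\cH_1=L^2(p^2d\mu)$. Let $Y_n$ be the orthonormal polynomials of $\cH_0$, extended to $\R^5$ as homogeneous harmonic polynomials. We write $h_n$ for the coefficients of $h$, and $\Pi$ for the projection that removes $h_0$ and $h_1$. The single layer potential $S$ of the unit sphere in $\R^5$ satisfies $SY_n=Y_n/(2n+3)$ in the closed ball. A displacement $\rho=1+h(\mu)$ of the boundary obeys the linearized equation $\rd_\tau h=\cA h$, where
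\[
\cA h=3\rd_\mu\big((1-\mu^2)h\big)+\cB h,\qquad \cB h=-15\rd_\mu\big((1-\mu^2)Sh\big).
\]
Here $\cB h$ is the normal velocity of the sheet $15h\,\delta_{\rho=1}$. The eigenvalues of $1-5S$ are $l_n=(2n-2)/(2n+3)$. With $\alpha_n^2=\frac{(n+1)(n+3)}{(2n+3)(2n+5)}$, we have
\[
\mu Y_n=\alpha_nY_{n+1}+\alpha_{n-1}Y_{n-1},\qquad\rd_\mu((1-\mu^2)Y_n)=-(n+2)\alpha_nY_{n+1}+(n+1)\alpha_{n-1}Y_{n-1}.
\]
Hence, in the variables $a_n=l_n^{1/2}h_n$, $n\ge2$, the equation $\rd_\tau h=\Pi\cA h$ reads
\begin{equation}\label{jacobi}
a_n'=c_na_{n+1}-c_{n-1}a_{n-1},\qquad c_n^2=\frac{36(n-1)n(n+1)(n+2)^2(n+3)}{(2n+3)^2(2n+5)^2}.
\end{equation}

\begin{lem}\label{decay}
Let $j\in\{0,1\}$, $n_0\ge2$ and $\delta>0$. There is a nonnegative quadratic form $Q$ in finitely many $h_n$ whose derivative along \eqref{jacobi} is at most $-\sum_{n\le n_0}h_n^2+\delta\|h\|_{\cH_j}^2$ for all $h\in\Pi\cH_j$.
\end{lem}

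\begin{proof}
\emph{Eigenvalues.} Suppose $h=\Pi h$, $ph\in\cH_0$ and $\Pi\cA h=\lambda h$ with $\operatorname{Re}\lambda\ge0$. We claim that $h=0$. By \eqref{jacobi},
\[
\operatorname{Re}\lambda\sum_{k\le n}|a_k|^2=c_n\operatorname{Re}(a_{n+1}\bar a_n),
\]
so $|a_n|^2+|a_{n+1}|^2\le|a_n+a_{n+1}|^2$. By the recurrence, the $n$-th coefficient of $ph$ is $a_n+a_{n+1}+O((|a_n|+|a_{n+1}|)/n)$. Hence $(a_n)$ is square summable, and the displayed identity forces $\lambda=i\lambda_0$ with $\lambda_0$ real. Up to a constant factor, $x_n=i^{-n}a_n$ is then real and solves $\lambda_0x_n=c_nx_{n+1}+c_{n-1}x_{n-1}$. As in \cite{Dom}, the quantity $T_n=c_n^2(x_n^2+x_{n+1}^2)-\lambda_0c_nx_nx_{n+1}$ satisfies $T_n-T_{n-1}=(c_n^2-c_{n-1}^2)x_n^2$. Since $c_{n+1}^2/c_n^2=1+2/n+O(n^{-2})$, we get $T_{n+2}\ge(1+2/n-Cn^{-2})T_n$ for large $n$. If $h\ne0$, this gives $x_n^2+x_{n+1}^2\gtrsim1/n$, a contradiction.

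\emph{Decay in the mean.} We show that for large $T$,
\begin{equation}\label{mean}
\frac1T\int_0^T\sum_{n\le n_0}(e^{t\Pi\cA}h)_n^2\,dt\le\frac\delta2\|h\|_{\cH_j}^2 .
\end{equation}
Since $\sum1/c_n=\infty$, the matrix in \eqref{jacobi} is essentially skew-adjoint by Carleman's criterion. It has no eigenvalues, so for $j=0$ the estimate is the RAGE theorem \cite[Theorem XI.115]{RS}.

For $j=1$, pass to $k=ph\in L^2(d\mu)$. The local part of $\cA$ becomes $3(1-\mu^2)\rd_\mu-3\mu-3$, which is a skew-adjoint operator minus $3$. By the Biot--Savart law, $\cB$ is a Calder\'on--Zygmund operator on $S^2$. Its symmetric part has kernel $O(|X-X'|^{-1})$ and is compact. By \eqref{ker}, $p\cB p^{-1}-\cB$ has kernel $O((p+p')^{-1/2})$ and is Hilbert--Schmidt. Also $(1-\Pi)\cA$ is bounded and of finite rank. So $\Pi\cA$ is a compact perturbation of the generator of a semigroup of norm $e^{-3t}$. Such a semigroup decays exponentially unless there is an eigenvalue with $\operatorname{Re}\lambda\ge0$ \cite[V.3--V.4]{EN}. This proves \eqref{mean}.

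\emph{The form.} The derivative of $\int_0^T(1-t/T)\sum_{n\le n_0}(e^{t\Pi\cA}h)_n^2dt$ along the flow is $-\sum_{n\le n_0}h_n^2$ plus the left side of \eqref{mean}. The functionals $h\mapsto(e^{t\Pi\cA}h)_n$ form continuous curves in the domain of the adjoint generator, and finite combinations of the coefficients are a core for it. Approximating by Riemann sums of such combinations gives $Q$.
\end{proof}

The shape of the eroding vortex is given by the solution $h^*=\Pi h^*$ of $(1-5S)h^*=\frac4{63}\Pi p^{-1}$. We have $\Pi p^{-1}=p^{-1}-\frac32+\frac52\mu$, and therefore
\begin{equation}\label{hstar}
\cA h^*+\tfrac27(5\mu^2-1)=\tfrac47\mu .
\end{equation}
The expansion $p^{-1}=\sum\frac{(-1)^n(2n+3)}{(n+1)(n+2)}C_n^{3/2}(\mu)$ and the Gegenbauer generating function give
\[
h^*=\frac2{63}\int_0^1\Big(\frac{25}{6t^2}-\frac12+\frac t3\Big)\Big[(1+2t\mu+t^2)^{-3/2}-1+3t\mu\Big]dt .
\]
Thus $h^*$ is smooth on $(-1,1]$, and
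\begin{equation}\label{hbounds}
|\rd_\mu^jh^*|\lesssim_j p^{-1-j},\qquad ph^*=\tfrac4{63}+O(p^{1/2}).
\end{equation}

We also need two facts about densities $f$ supported in the collar $|\rho-1|\le1/2$.

\begin{lem}\label{static}
(a) Let $|f|\le15$ and $D_1=\int|\phi_H-1||f|dX\to0$, with $f\le0$ for $\rho<1$ and $f\ge0$ for $\rho>1$. There is $h\in\cH_0$ such that
\[
\tfrac{45}2\|h\|_{\cH_0}^2\le(1+o(1))D_1,\qquad15h_n=\int fY_n\,dX+o(D_1^{1/2}),\qquad E[f]=\tfrac{225}2\sum\frac{h_n^2}{2n+3}+o(D_1).
\]
(b) Let $k$ range over kernels that are equicontinuous away from the diagonal and the axis, and whose rotational averages are bounded by that of $C|X/\rho-X'/\rho'|^{-1}$ in $\R^3$. Suppose $\int(\int|f|d\rho)^2d\mu\lesssim Z$, and $\int_{|\rho-1|>\theta,\,s>\theta}|f|d\sigma\lesssim_\theta Z$ for each $\theta>0$. Then for each $\delta>0$ and all small $Z$,
\[
\Big|\iint k\,ff'\,d\sigma\,d\sigma'\Big|\le\delta Z+C_\delta\sum_{n\le n_\delta}\Big(\int fY_n\,dX\Big)^2 .
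\]
\end{lem}

\begin{proof}
(a) Let $\theta=D_1^{1/6}$ and $15h=\int_{|\rho-1|<\theta}f\rho^4d\rho$. The first bound is the bathtub principle on each ray. The part of $f$ in $|\rho-1|\ge\theta$ has mass $O(D_1/\theta)$, hence $\dot H^{-1}$ norm $O((D_1/\theta)^{7/10})$. Moving the rest radially to the sphere costs $O((\theta D_1)^{1/2})$ in $\dot H^{-1}$. Both errors are $O(D_1^{7/12})$.

(b) By Schur's test on $S^2$, small neighborhoods of the diagonal and of the poles contribute at most $\delta Z/2$. On the sphere, the remaining kernel is uniformly approximated by finite sums of the kernels $s^2Y_i\otimes s^2Y_j$. The second hypothesis and equicontinuity extend the approximation to the collar.
\end{proof}

\subsection{The moving frame}

Let $a_0$ be small. The datum is $\omega_0=a_0^{-2}bs\,\xi_0$ with $0\le\xi_0\le15$. It will be specified in Section \ref{secB}. It is supported within $a_0^{1/2}$ of $(R_0,0)$, and it has $\|u_0\|_{L^2}^2\simeq P(0)\simeq a_0^3$. We write $\omega=Abs\,\xi$ with $A=a_0^{-2}(1+C_0\nu)$, where $C_0$ is a large constant.

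Given $R(t)$ and $a(t)$, put $U=Ab(R)a^2$. Use the variables $x=(r-R)/a$, $s/a$ (again called $s$), $u/U$ (again called $u$), and $d\tau=U\,dt/a$. A prime on a function of time means $d/d\tau$, and $b$ without argument now means $b(R)$. Set
\[
\eps=\frac a{\ell(R)},\qquad\kappa=\frac\nu{Ua},\qquad V=\frac{R'}a,\qquad\beta=-\frac{a'}a,\qquad B=\frac{b(r)}{b(R)},\qquad\bar a=a_0b^{-3/7}.
\]
In these variables $\xi$ is carried by $W=u-Ve_x+\beta X$, and $B=1+\eps x+O(\eps^2x^2)$ for $|x|\le c_0/\eps$. For $F$ supported in $\rho\le3$, equation \eqref{xi} gives
\begin{equation}\label{weak}
\frac d{d\tau}\int F\xi\,d\sigma=\int\xi\big(\rd_\tau F+\dv(FW)\big)d\sigma+O(\kappa\|F\|_{C^{1,1}}),\qquad\dv W=3\beta-u^x\rd_x\log B .
\end{equation}

Let $\chi$ be a radial cutoff, equal to $1$ for $\rho\le2$ and to $0$ for $\rho\ge3$. With $K=10$, define
\[
\zeta=\xi-\xi_H,\qquad z_n=\frac1{15}\int\chi Y_n\zeta\,dX,\qquad\tilde z_n=z_n-\eps h^*_n,
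\]
\[
D=\int B^{K+2}|\phi_H-1||\zeta|\,dX,\qquad D_\flat=\int\frac{B^{K+2}|\phi_H-1||\zeta|}{\langle X\rangle^3}dX,\qquad Z=\int_{\rho\le3}|\phi_H-1||\zeta|\,d\sigma .
\]
While $D$ is small, the implicit function theorem lets us fix $(R,a)$ by $z_0=z_1=0$. We work on a time interval on which
\begin{equation}\tag{B}\label{B}
D\le\delta_0,\qquad\tfrac12\le a/\bar a\le2,\qquad1\le V\le3,\qquad\kappa\le\eps .
\end{equation}
The symbol $o(1)$ refers to $\delta_0,a_0\to0$, and $\nu$ is always small depending on $a_0$. Note that $Z=o(1)$. From \eqref{B},
\begin{equation}\label{powers}
(\log b)'=\eps V,\qquad U\simeq b^{1/7},\qquad\eps\simeq a_0b^{-3/7-\vartheta},\qquad\kappa/\eps\simeq\nu a_0^{-2}b^{5/7+\vartheta}.
\end{equation}
Since $\int_{R_0}^\infty b^{-1/7}dR<\infty$, the physical length of the interval is at most a constant $T_0$, which does not depend on $R_0$. Lemma \ref{green} gives $P\lesssim a_0^3$.

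\begin{lem}\label{confine}
Assume \eqref{B}. For suitable constants $R_0$ and $r_*>0$, consider in physical variables the box $\{r_*\le r\le R_0+2+C(R-R_0),\ s\le1\}$. Outside the box, the vorticity and its first two derivatives are $O(\exp(-c(1+\mathrm{dist}^2)/\nu))$, where $\mathrm{dist}$ is the distance to the box. For $r\ge r_*/2$ we have $0\le\xi\le15$.
\end{lem}

\begin{proof}
We work in physical variables. The sign is preserved by \eqref{vort}. By continuity we may assume that $\xi\le16$ for $r\ge r_*/2$ and that $\omega\le1$ outside the box. For $\nu>0$, \eqref{powers} then gives $\|u\|_{L^\infty}\le\nu^{-C}$, and parabolic smoothing gives $\|u\|_{H^k}\le\nu^{-C_k}$.

At radius $r$, the near part of $\Phi$ is dominated by the potential of a density of size $Ab(r)$ and mass $a_0^3/\bar b(r)$. By \eqref{FS} and Lemma \ref{green}, for $r\ge r_*$ and $s\le3$,
\[
|u^r|\lesssim b(r)^{1/5}\ell(r)^{-2/5}+C_{r_*}a_0^3,\qquad\text{and}\qquad|u|\le C_{r_*}a_0^{1/2}\ \text{ if }s\ge1/4 .
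\]
For $r\le R_0$, the term $b^{1/5}\ell^{-2/5}$ is $O(r)$ in the flat case, and $O(1)$ for $r\ge1$ in the hyperbolic case. For $r\ge R$ and $s\le3$, the bound on $D$ gives $|u|\lesssim U$. For $s\ge2$, local elliptic estimates give $|u|\lesssim1$. Take $r_*=e^{-CT_0}/4$ in the flat case, and $r_*=1$, $R_0=CT_0+4$ in the hyperbolic case. Then trajectories starting in the support stay in the box, at a fixed distance from its complement. This settles $\nu=0$.

For $\nu>0$, the measure $\omega\,dr\,ds$ is a multiple of the law of a diffusion with drift $u-\nu\nb\log(bs)$ and noise $\sqrt{2\nu}$, killed on the axes. The Gaussian tail of the noise gives the stated bound for the mass outside the box. Interpolation with the $H^k$ bounds makes it pointwise. Finally, the maximum principle for \eqref{xi} on $r\ge r_*/2$ gives $\xi\le15$ if $C_0$ is large.
\end{proof}

In particular, the solution stays smooth as long as \eqref{B} holds. On the box, $b(r)\le\nu^{-C}$. So the vorticity outside it contributes $O(\nu^\infty)$ to every quantity below, and we ignore it.

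We return to the moving frame. Put $\eps_X=\rd_x\log B\simeq\eps B^{-\vartheta}$. On the box, $\eps_Xs\lesssim1$. The bound on $P$ and Lemma \ref{green} give
\begin{equation}\label{far}
\int B^{2+\vartheta}\xi\,dX\lesssim\eps^{-1/3},\qquad|\Phi_{\rm far}|+\eps_X^{-1}|\nb\Phi_{\rm far}|\lesssim\eps^{8/3}B^{-1-4\vartheta}.
\end{equation}
Together with \eqref{FS}, this shows that $w=u-v[\xi_H]$ satisfies $|w|+|w^s|/s=o(1)$ where $B\ge1/4$. For $\rho\le3$, with integrals restricted to near pairs,
\begin{equation}\label{expand}
u=v[\xi_H]+\eps u_1+v[\zeta]+O\Big(\eps^2+\eps\int\frac{\langle X'\rangle|\zeta(X')|}{\dd(\dd+s')^2}dX'\Big).
\end{equation}
The field $u_1$ is Lipschitz. To compute it, note that $\phi[\frac32x\xi_H]=\frac9{14}\mu$ on the unit sphere. There the stream function generated by $\xi_H$ is $(1-\mu^2)(1+\frac87\eps\mu)+O(\eps^2)$, and $u^\rho=-B^{-1}\rd_\mu\psi$. Hence
\begin{equation}\label{u1}
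u_1^\rho=\tfrac27(5\mu^2-1)-\tfrac67\qquad\text{on }\rho=1.
\end{equation}

\begin{lem}\label{modul}
Assume \eqref{B}, and let $\cE=D_\flat+\eps^2+\kappa$. Then
\[
\beta=\tfrac67\eps+O(\cE),\qquad V=2+\tfrac47\eps+O(|\tilde z_2|+\cE),\qquad\tilde z_n'=(\Pi\cA\tilde z)_n+O_n(\cE)\quad(n\ge2).
\]
\end{lem}

\begin{proof}
Use \eqref{weak} with $F=\chi s^2Y_n$. The part $\xi_H$ gives $15\int(1-\mu^2)Y_nW^\rho d\mu$. The terms linear in $\zeta$ have the form $\int k\zeta\,dX$, with $k$ Lipschitz and $O(\rho^{-3})$. On the sphere, $k$ is the polynomial for which this integral would be $15(\cA z)_n$. Replacing $k$ by the corresponding combination of the $\chi Y_j$ costs $O(D_\flat)$.

In the quadratic term $\int\zeta\,v[\zeta]\cdot\nb F\,d\sigma$, the source in $\rho\ge4$ contributes $O(D_\flat)$. With $f=\zeta\one_{\rho\le4}$ and $\phi=\phi[f]$, the rest is $-\int\Delta\phi\,(\mathbf a\cdot\nb\phi+a_1\phi)dX$ with smooth compactly supported $\mathbf a$ and $a_1$. Integration by parts bounds it by $CE[f]$, which is $O(D_\flat)$ by Lemma \ref{static}(a) and \eqref{FS}. Since $\int_{\rho\le4}|\zeta|dX\lesssim D_\flat^{1/2}$, we obtain
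\[
z_n'=\big(\cA z+\beta-(V-2)\mu+\eps u_1^\rho\big)_n+O\big(\cE+(|V-2|+|\beta|)D_\flat^{1/2}\big).
\]
Now take $n=0$, $n=1$ and $n\ge2$, and use \eqref{u1}, \eqref{hstar} and $\eps'=-(\beta+\eps V\ell'(R))\eps$.
\end{proof}

\subsection{Key estimates and proof of Theorems \ref{thm1} and \ref{thm2}}

\begin{prop}\label{key1}
Assume \eqref{B}, with $\delta_0$ and $a_0$ small. There is a function $\cL(\tau)$ with $D/4-C\eps\le\cL\le2D+C\eps$ such that
\begin{align}
\cL'&\le\tfrac35\eps\cL+C(\eps^2+\kappa),\label{L1}\\
\cL'&\le-2\eps\cL+C(\eps D_\flat+\eps^2+\kappa).\label{L2}
\end{align}
There is also a function $\mathsf E=(1+o(1))b^3a^7$ with $|(\log\mathsf E)'|\lesssim\eps D^{7/5}+\eps^2+\kappa$.
\end{prop}

\begin{prop}\label{key2}
For small $a_0$ there is an admissible datum, independent of $\nu$, with the following property. The conditions \eqref{B} hold strictly at $\tau=0$, and $D\lesssim\eps$ for as long as \eqref{B} and $\kappa\le\eps^{3.1}$ hold.
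\end{prop}

We first deduce the theorems from these two propositions.

\begin{proof}[Proof of Theorems \ref{thm1} and \ref{thm2}]
Fix $\delta_0$, then $\delta_1\ll\delta_0$, and then $a_0$. Consider the maximal interval on which \eqref{B} and $\kappa\le\delta_1\eps$ hold. Until the first time at which $\kappa=\eps^{3.1}$, we have $D\lesssim\eps$. Let $b_1$ and $\eps_1$ be the values at that time. By \eqref{powers}, $\eps_1\to0$ as $\nu\to0$.

Lemma \ref{modul} gives $V=2+o(1)$, so $\frac35\eps\le\frac13(\log b)'$. At later times, \eqref{L1} and \eqref{powers} therefore give
\[
D\lesssim\eps_1(b/b_1)^{1/3}+\kappa/\eps,\qquad\kappa/\eps\simeq\eps_1^{2.1}(b/b_1)^{5/7+\vartheta}.
\]
Since $\kappa/\eps\le1$, the first term is $O(\eps_1^{1-2.1\cdot7/15})=O(\eps_1^{0.02})$. Thus $D\le\delta_0/2$. All these bounds are powers of $b$, so
\[
\int|(\log\mathsf E)'|d\tau\lesssim\int(D^{7/5}+\eps+\kappa/\eps)\,d\log b\lesssim a_0+\delta_1 .
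\]
Hence $a/\bar a$ stays close to $1$, and no condition in \eqref{B} can fail. The interval ends only when $\kappa=\delta_1\eps$, or, if $\nu=0$, when $R$ becomes infinite.

In physical time, $d\log b/dt\simeq b^{1/7-\vartheta}$. For $\nu=0$, $R$ becomes infinite at a time $T_*\le T_0$, and $T_*-t\simeq b^{\vartheta-1/7}$. Since $\|u^0\|_{L^\infty}\gtrsim b^{1/7}$, this gives the stated lower bounds.

For $\nu>0$, let $t_\nu$ be the end of the interval. At that time $b=b_\nu\simeq(\delta_1a_0^2/\nu)^{7/(5+7\vartheta)}$. Since $\xi$ is close to $\xi_H$, the energy dissipated in time $d\tau$ is at least $ca_0^3\kappa\,d\tau$. While $b$ grows from $b_\nu/2$ to $b_\nu$, we have $\int\kappa\,d\tau\simeq\delta_1$. This takes a physical time $O(b_\nu^{\vartheta-1/7})\le C\nu^\gamma$, where $\gamma=(1-7\vartheta)/(5+7\vartheta)$ and $C$ depends on $a_0$ and $\delta_1$. We have proved \eqref{main}.

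Finally, fix $t<T_*$. On $[0,t]$ we have $u^\nu\to u^0$ in $H^k$, so the dissipation tends to zero and the parameters $(R,a)$ converge. For small $\nu$ this gives $t<t_\nu\le t+C(T_*-t)$. Hence $t_\nu\to T_*$.
\end{proof}

\subsection{Proof of Proposition \ref{key1}}

Let $\zeta_1$ be the part of $\zeta$ in the collar $|\rho-1|\le1/2$, and let $\zeta_2=\zeta-\zeta_1$. Then $\int B^{K+2}|\zeta_2|dX\lesssim D$. We call a term \emph{compact} if, for each $\delta>0$, it is bounded by $\delta Z+C_\delta\sum_{n\le n_\delta}\tilde z_n^2+o(D)+C_\delta\eps$. By Lemma \ref{static}(b), $E[\zeta_1]$ is compact. We write $\equiv$ for equality up to compact terms and $O(\kappa/\eps)$.

\medskip\noindent\emph{Step 1: the main functional.} Let $g(B)$ be smooth, with $g=0$ for $B\le1/4$ and $g=1$ for $B\ge1/2$. Let $E_g=\frac12\iint gg'(BB')^{3/2}\cG\,\xi\xi'$ be the energy of $g\xi$, and put
\[
J=\int B^{K+2}\xi\,dX,\qquad\mathsf E=\tfrac7{20}b^3a^7E_g,\qquad\cL_0=4\log\frac J4-\frac{20}7\log\frac{7E_g}{20}.
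\]
By Lemma \ref{green}, \eqref{FS} and \eqref{far},
\[
J=4+\int B^{K+2}\zeta\,dX+O(\eps),\qquad E_g=\frac{20}7+\int B^{K+2}\phi_H\zeta\,dX+E[\zeta_1]+o(D)+O(\eps).
\]
Both integrals are $O(D+\eps)$, because $z_0=0$. Since $(1-\phi_H)\zeta\ge0$, and since $z_0=z_1=0$ allows us to use Lemma \ref{static}(a) with $n\ge2$, we get
\begin{equation}\label{coerc}
\cL_0=D-E[\zeta_1]+o(D)+O(\eps),\qquad0\le E[\zeta_1]\le(\tfrac57+o(1))D .
\end{equation}

\noindent\emph{Step 2: the energy.} Up to a constant, $\mathsf E$ is the physical energy of $g\omega$. Let $\psi_g$ be the stream function of $g\omega$. Since $u\cdot\nb\psi=0$, the inviscid part of the derivative of this energy is
\[
\iint\omega\psi_g(\rd_t+u\cdot\nb)g\,dr\,ds+\iint g\omega\,u\cdot(\nb\psi_g-g\nb\psi)\,dr\,ds .
\]
We estimate it in the moving frame, where $u$ and $u^s/s$ are bounded on the support of $g$. In the first integral the derivative of $g$ is $O(\eps)$. The kernel of the second contains the factor $g(X')-g(X)=O(\eps|X-X'|)$. In both, near pairs contribute only when the two points lie in $\{1/8\le B\le3/4\}$, where $\xi$ has mass $O(D)$. They give $O(\eps D^{7/5})$ by \eqref{FS}. Far pairs give $O(\eps^{8/3})$ by \eqref{far}. After two integrations by parts, the viscous term is $O(\kappa\int g^2B^3\xi^2dX+\kappa)=O(\kappa)$. This proves the claim on $\mathsf E$.

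\med\skip0=0pt\relax
\medskip\noindent\emph{Step 3: the impulse.} Up to a constant, $b^{15/7}a^5J$ equals $b(R)^{1/7-K}\iint b(r)^{K+1}s^2\omega\,dr\,ds$. Also, $\cL_0$ is unchanged up to a constant if $J$ and $E_g$ are replaced by $b^{15/7}a^5J$ and $\mathsf E$. By \eqref{vort},
\[
J\,\big(\log(b^{15/7}a^5J)\big)'=(\tfrac17-K)\eps VJ+\int B^{K+2}\xi\Big[(K+1)\eps_Xu^x+\frac{2u^s}s\Big]dX+O(\kappa).
\]
By \eqref{far}, far pairs contribute $O(\eps^3)$ to the integral. For near pairs, replacing $\cG$ by $G$ gives the kernel
\[
(BB')^{3/2}B^K\big[\eps_X\big((2K+1)G+(K+1)s\rd_sG\big)-2\rd_xG\big],
\]
and $\cG-G$ adds $O(\eps_X^2B^{K+3}|X-X'|G)$. Symmetrize in $(X,X')$ and use $\eps_Xs\lesssim1$. The result is $O(\eps_XB^{K+3}G)$. If one of the points lies in $\rho\le3$, it equals $\eps\Lambda+O(\eps^2\langle X-X'\rangle G)$, where
\[
\Lambda=K(2G-3\Gamma)-\Gamma,\qquad\Gamma=\tfrac12\big(G+(x-x')\rd_xG\big).
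\]
Note that $\Gamma$ is the kernel of $-\rd_x^2\Delta^{-2}$. The same symmetrization shows that
\begin{equation}\label{virial}
\iint(2G-3\Gamma)ff'\,dX\,dX'=\int f\,v[f]\cdot\nb(xs^2)\,d\sigma .
\end{equation}
In the unit ball $2\Gamma*\xi_H=1-\frac37(\rho^2+2x^2)$. Hence $\iint\Gamma\xi_H\xi_H'=8/7$ and $\iint\Lambda\xi_H\xi_H'=8K-8/7$.

Insert $\xi=\xi_H+\zeta_1+\zeta_2$. The $\zeta_1\zeta_1$ term is $\eps$ times a compact term. The $\zeta_1\zeta_2$ term is $o(\eps D)$, since $G*|\zeta_1|=o(1)$.

For the $\zeta_2\zeta_2$ term, cut the support into dyadic shells in $B$. Let $I_j$ be the mass of $|\zeta_2|$ in a shell, and let $E_j$ be the integral of $B^3G|\zeta_2||\zeta_2'|$ over its near pairs. We have $E_j\lesssim B^3I_j^{7/5}$ by \eqref{FS}, and $E_j\lesssim1$ because the total energy is bounded. So the shell contributes at most
\[
C\eps B^{K-\vartheta}E_j\lesssim\eps\,B^{1/7-\vartheta}\min\{1,B^{-3}D^{2/5}\}\cdot B^{K+2}I_j .
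\]
Since $0<1/7-\vartheta<3$, the sum over shells is $o(\eps D)$.

The constant terms cancel when $V=2$, and $4/J=1+O(D+\eps)$. Together with Step 2, this gives
\begin{equation}\label{L0}
\eps^{-1}\cL_0'\equiv(\tfrac47-4K)(V-2)+\int B^{K+2}\big(\tfrac27-2K+2\Lambda*\xi_H\big)\zeta\,dX .
\end{equation}

\noindent\emph{Step 4: removal of the linear term.} Put
\[
F=\tfrac4{21}x-\tfrac13xs^2-\tfrac8{21}xs^2(1-\rho^2),\qquad F_c=\chi\,(F-Kxs^2),\qquad\tilde F=F_c+Kxs^2 .
\]
On the sphere $\rd_\mu F=\mu^2-\frac17$, and $\int\xi_H\rd_xF\,d\sigma=\frac47$. Apply \eqref{weak} to $F_c$. The term containing $\beta\xi_H$ vanishes, because $F_c$ is odd in $x$. By the three-dimensional Biot--Savart law, the symmetrized kernel of $\int\zeta_1v[\zeta_1]\cdot\nb F_c\,d\sigma$ is $O(|X-X'|^{-1})$, so this term is compact. The quadratic terms that involve $\zeta_2$ are $o(Z+D)$ by \eqref{ker}. Those that involve $V-2$ or $\beta$ are compact by Lemma \ref{modul}. Hence
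\[
\Big(\int F_c\xi\,d\sigma\Big)'\equiv\int\zeta W_H\cdot\nb F_c\,d\sigma+\int\xi_Hv[\zeta]\cdot\nb F_c\,d\sigma-(\tfrac47-4K)(V-2).
\]
Add this to \eqref{L0}. Use the linearization of \eqref{virial} at $\xi_H$, and $v^\rho=-\rd_\mu(s^2\phi)$ on the sphere. The result is
\[
\eps^{-1}\Big(\cL_0+\eps\int F_c\xi\,d\sigma\Big)'\equiv\int B^{K+2}\cR\zeta\,d\sigma,\qquad\cR=s^2\big(\tfrac27-2\Gamma*\xi_H+15S[\mu^2-\tfrac17]\big)+W_H\cdot\nb\tilde F .
\]
In the ball, $15S[\mu^2-\frac17]=\frac27+\frac37(5x^2-\rho^2)$ and $W_H=(3(1-x^2-2s^2),3xs)$. Direct substitution gives
\begin{equation}\label{ratio}
\frac{\cR}{\phi_H-1}=-\frac47s^2+\frac8{21}(1-2s^2)^2+\frac{16}{21}x^2s^2\qquad(\rho<1).
\end{equation}
The function $\cR$ is smooth up to the sphere from each side. The normal derivatives of its single layer term and of $W_H\cdot\nb\tilde F$ jump by $-15s^2(\mu^2-\frac17)$ and $15s^2(\mu^2-\frac17)$. So $\cR$ is $C^1$, and the ratio \eqref{ratio} is continuous across the sphere. Given $\delta>0$, there are therefore $\theta,c_\delta>0$ such that
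\[
\cR\zeta\le\big((\tfrac47+\delta)s^2-c_\delta\big)|\phi_H-1||\zeta|\qquad\text{for }\rho\le1+\theta .
\]
For large $\rho$, we have $\cR=s^2(\frac27-2K+O(\rho^{-3}))\le-10s^2$.

\medskip\noindent\emph{Step 5: the exterior.} Let $\Theta(\rho)$ be smooth and nondecreasing. Let it vanish for $\rho\le1+\theta/2$, have $\Theta'>0$ for $\rho\ge1+\theta$, and equal $1-1/\rho$ for large $\rho$. Outside the ball, $W_H^\mu=-(1-\mu^2)(2+\rho^{-3})/\rho$ and $W_H^\rho=-2\mu(1-\rho^{-3})$. Hence $W_H\cdot\nb(\mu\Theta)\le0$ everywhere, and it is at most $-c_\theta\rho^{-2}$ for $\rho\ge1+\theta$. Put
\[
\mathcal C=\tilde\eps\int g\,\mu\Theta\,\xi B\,d\sigma,\qquad\tilde\eps=\eps(a/\bar a)^2\simeq\eps .
\]
This is a function of $R$ times the physical integral $\iint g\mu\Theta\,\omega\,dr\,ds$.

Since $(\int\xi s\,ds)^2\lesssim\int\xi s^3ds$, the Cauchy--Schwarz inequality on $\operatorname{supp}(g\Theta)$ gives $\int\xi B\,d\sigma\lesssim_\theta(D/\eps)^{1/2}$ and $\int\xi B\rho^{-1}d\sigma\lesssim_\theta D^{1/2}$. So $|\mathcal C|\le\delta D+C_\delta\eps$. The derivatives of $g$ and of the prefactor contribute at most $\eps(\delta D+C_\delta\eps)$ to $\mathcal C'$, and the term $\beta X$ contributes $\eps(o(D)+O(\eps))$. We also have $(w-(V-2)e_x)\cdot\nb(\mu\Theta)=o(s^2+\rho^{-2})$. The viscous term produces an integral over the axis. It is nonpositive for $x>0$, and it is $O(\kappa)$ for $x<0$, where $g$ is supported in $|x|\lesssim1/\eps$. The other viscous terms are $O(\kappa)$.

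Choose $K'$ so large that $\cR+\frac14K'W_H\cdot\nb(\mu\Theta)\le-10s^2-\rho^{-2}$ for $\rho\ge1+\theta$. Applying the last estimates with $\delta/K'$ in place of $\delta$, we find that $\cL_1=\cL_0+\eps\int F_c\xi\,d\sigma+K'\mathcal C$ satisfies
\[
\eps^{-1}\cL_1'\le\min\{\tfrac47D,\ -5D+CD_\flat\}+C\delta D-c_\delta'Z+(\text{compact})+C_\delta\kappa/\eps .
\]

\noindent\emph{Step 6: the compact terms.} By \eqref{coerc}, $D=\cL_1+E[\zeta_1]+O(\delta D)+O_\delta(\eps)$, and $E[\zeta_1]$ is compact. Bound the sum of all compact terms by $c'_\delta Z+C'\sum_{n\le n_0}\tilde z_n^2+o(D)+C'\eps$. Take $Q$ from Lemma \ref{decay} with $j=0$ and parameter $\delta/C'$, and set $\cL=\cL_1+C'\eps Q(\tilde z)$. By Lemmas \ref{static}(a) and \ref{modul},
\[
Q(\tilde z)'\le-\sum_{n\le n_0}\tilde z_n^2+C\delta D/C'+o(D)+O(\eps).
\]
Fix $\delta$ small, and then $\delta_0$ and $a_0$. Since $4/7<3/5$ and $2/7>1/4$, the bounds on $\cL$ and the inequalities \eqref{L1} and \eqref{L2} follow. \qed

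\subsection{Proof of Proposition \ref{key2}}\label{secB}

Throughout this section $\kappa\le\eps^{3.1}$. Put
\[
y=\rho-1-\eps h^*(\mu),\qquad p_0=\eps^{0.62},\qquad p_1=\eps^{0.02},\qquad L=\eps^{-0.19},
\]
\[
\Xi=\eps^{1.004}|\log(s+\eps)|+\eps^{1.195}|x| ,
\]
\[
\cU^\pm=\{p\ge p_1,\ p^2y\le\pm\eps^{1.03}\}\cup\{p\le p_1,\ x\ge-L,\ \Psi\ge-\tfrac8{21}\eps\mp\Xi\}.
\]
On $\cU^\pm$ we have $\Xi=o(\eps)$. By \eqref{hbounds}, on the surface $y=0$ we have $\Psi=-\frac8{21}\eps\,(1+O(p^{1/2}+\eps/p))$. So $\cU^-\subset\cU^+$ are balls with a thin tail, and the vorticity will jump between their boundaries.

\medskip\noindent\emph{The datum.} In the frame $(R_0,a_0)$, let $\xi_0$ be a mollification, at scale $\eps^{10}$, of $15$ times the indicator of
\[
\{p\ge p_0,\ y\le0\}\cup\{p\le p_0,\ x\ge-2L,\ \Psi\ge-\tfrac8{21}\eps\}.
\]
The corresponding velocity is admissible. Since $h^*_0=h^*_1=0$, the conditions $z_0=z_1=0$ move the frame by $O(\eps^{1.6})$ only.

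\medskip\noindent\emph{The bootstrap.} Put $\varpi=(p-p_0)_+$ and $\tilde\zeta=\xi-15\cdot\one_{y<0}$, so that $y\tilde\zeta\ge0$. With a smooth cutoff to the collar understood, let
\[
\eta=(\varpi/p)\tilde\zeta,\qquad N=\int\varpi^2y\tilde\zeta\,d\sigma .
\]
By the bathtub principle, $\int(p\int|\eta|d\rho)^2d\mu\lesssim N$. We propagate three statements:
\begin{enumerate}
\item[(i)] $D\le C_1\eps$;
\item[(ii)] $N\le C_2\eps^{3.1}$;
\item[(iii)] $\xi=15-O(\nu)$ on $\cU^-$, and $\xi=O(\nu^\infty)$ on $\{x\ge-L\}\setminus\cU^+$, except within distance $\eps^{3/2}$ of the boundaries of these sets.
\end{enumerate}
They hold at $\tau=0$. Whenever $C_1$ or $C_2$ enters an estimate below, there is a positive power of $\eps$ to spare. The errors $O(\nu)$ in (iii) are $O(\kappa)$ and will not be mentioned again.

\medskip\noindent\emph{Step 1: crude bounds.} By (iii), the support of $\zeta$ in $x\ge-L+1$ lies in $\{|\Psi|\lesssim\eps\}$, and $|\rho-1|\lesssim\eps/p$ on it when $p\ge p_0/2$. Therefore
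\[
\cE\lesssim\eps^2|\log\eps|+L^{-3}D+\kappa\lesssim\eps^{1.56}.
\]
By Lemma \ref{modul}, $\eps'\ge-\frac65\eps^2$. So \eqref{L2} gives $\cL\lesssim\eps$, which improves (i).

Split $\zeta=\zeta^a+\eta+\zeta^r$, where $\zeta^a=(15\cdot\one_{y<0}-\xi_H)\one_{p>p_0/2}$. In $x\ge-L+1$, the remainder $\zeta^r$ is bounded by $C\min\{1,p_0/p\}$. Taking moments gives
\[
15\tilde z_n=\int\eta Y_n\,dX+O(\eps^{1.56}).
\]
In particular $|\tilde z_n|\lesssim N^{1/2}+\eps^{1.56}$, so $V-2$ and $\beta$ are $O(\eps)$.

We have $\int B^{K+2}|\zeta|dX\lesssim C_1\eps$. By \eqref{FS}, for $|x|\le2L$ and bounded $s$,
\begin{equation}\label{crude}
|W-W_H|\lesssim_{C_1}\eps^{2/5},\qquad|W^s-W_H^s|/s\lesssim_{C_1}\eps^{1/5}.
\end{equation}
Consequently $W^\mu=-(3+o(1))(1-\mu^2)$ on the \emph{layer} $\{p\ge p_0,\ |\rho-1|\lesssim\eps/p\}$. Integrating \eqref{ker} separately over $p'\ll p$, $p'\simeq p$ and $p'\gg p$, we find on the layer
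\begin{equation}\label{layer}
|v[\zeta^a]|+|W-W_H|\lesssim\eps p^{-1/2}|\log\eps|,\qquad|v[\zeta^r]|\lesssim\eps p_0p^{-3/2}|\log\eps|+\eps^{1.56}.
\end{equation}
Next, split the integral defining $v[\eta]$ at $\dd=\theta$. The inner part is $O(\theta)$. The outer part is $O(p^{-1}(N/\theta)^{1/2})$ by the Cauchy--Schwarz inequality. Hence
\begin{equation}\label{veta}
|v[\eta]|\lesssim p^{-1}N^{1/3}.
\end{equation}

\noindent\emph{Step 2: the normal velocity.} Let $D_\tau=\rd_\tau+W\cdot\nb$. We claim that, on the layer,
\begin{equation}\label{Dy}
D_\tau y=-6\mu y+v[\eta]\cdot\nb y+O(|\tilde z_2|+\mathrm{Res}),\qquad\mathrm{Res}=\big(\eps^2p^{-2}+\eps p_0p^{-3/2}\big)|\log\eps|+\eps^{1.56}.
\end{equation}
By \eqref{WH} and \eqref{hbounds},
\[
W_H\cdot\nb y=-6\mu y+3\eps\rd_\mu((1-\mu^2)h^*)+O(\eps^2p^{-2}).
\]

We next show that $v^\rho[\zeta^a]=\eps\cB h^*+O(\mathrm{Res})$. Let $\varsigma$ be the value of $\eps h^*$ at the point of evaluation. The uniform shell between the radii $1$ and $1+\varsigma$ is a difference of two Hill vortices. Its radial velocity is $10\mu\varsigma+O(\eps^2p^{-2})$, and $10\mu\varsigma=\cB\varsigma$. What remains of $\zeta^a$ is a layer of signed thickness $\eps h^*(\mu')\one_{p'>p_0/2}-\varsigma$, which vanishes at $\mu'=\mu$. Move both the source point and the point of evaluation radially to the sphere. This changes the kernel by at most the right side of \eqref{ker} times $\min\{1,(\eps/p+\eps/p')/\dd\}$, where $\dd$ is now measured on the sphere. By \eqref{hbounds}, each of the three ranges of $p'$ contributes $O(\eps^2p^{-2}|\log\eps|)$. Removing the truncation at $p_0/2$ costs $O(\eps p_0p^{-3/2})$.

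The tangential part of $v[\zeta^a]\cdot\nb y$, the velocity $v[\zeta^r]$, the term $\rd_\tau y$ and the remainder in \eqref{expand} are all $O(\mathrm{Res})$, by the bounds that gave \eqref{layer}. By Lemma \ref{modul} and \eqref{u1}, the terms of order $\eps$ add up to $\eps\big(\cA h^*+\frac27(5\mu^2-1)-\frac47\mu\big)$. This vanishes by \eqref{hstar}, and \eqref{Dy} follows. Note that $\int_{p\ge p_0}p^2\mathrm{Res}^2d\mu\lesssim\eps^{3.1}$.

\medskip\noindent\emph{Step 3: the weighted energy.} We have $D_\tau\varpi^2\le(-6(1-\mu)+o(1))\varpi^2$ on the layer, and $\dv W=o(1)$. The function $\varpi^2y$ is bounded in $C^{1,1}$ on the collar. So \eqref{weak} and \eqref{Dy} give
\[
N'\le-5N+\int\eta\,\mathbf Y\cdot v[\eta]\,d\sigma+C\tilde z_2^2+C\eps^{3.1},\qquad\mathbf Y=p\varpi\nb y .
\]
Here $|\mathbf Y|\lesssim p^2$ and $|\nb\mathbf Y|\lesssim p^{3/2}$. For $p\simeq p'$, the symmetrized Biot--Savart kernel of the integral is $O((s|\nb\mathbf Y|+|\mathbf Y|)/|X-X'|)=O(pp'/|X-X'|)$. In the other cases, \eqref{ker} bounds its rotational average by $Cpp'(p+p')^{-1/2}$. We may therefore apply Lemma \ref{static}(b) to $f=p\eta$, with $Z$ replaced by $N$. This gives
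\[
N'\le-4N+C'\sum_{n\le n_0}\tilde z_n^2+C\eps^{3.1}.
\]
Up to $O(\eps^{1.56})$, the $\tilde z_n$ are the coefficients of the function $\frac1{15}\int\eta\,d\rho$, whose norm in $\cH_1$ is $O(N^{1/2})$. Take $Q$ from Lemma \ref{decay} with $j=1$ and $\delta$ small. Then $0\le Q(\tilde z)\lesssim N+\eps^{3.1}$, and by Lemma \ref{modul}
\[
(N+C'Q)'\le-c\,(N+C'Q)+C\eps^{3.1}.
\]
Since $\eps'=O(\eps^2)$, this improves (ii).

\medskip\noindent\emph{Step 4: barriers.} We show that the flow of $W$ strictly leaves $\cU^-$, and strictly enters $\cU^+\cup\{x\le-L\}$, on every face of their boundaries. This remains true if $W$ is changed by $O(\eps^{3/2})$.

On the faces $p^2y=\pm\eps^{1.03}$, $p\ge p_1$, the estimates \eqref{Dy}, \eqref{veta} and (ii) give
\[
D_\tau(p^2y)=(-6+o(1))p^2y+o(\eps^{1.03}).
\]

On the faces $\Psi=-\frac8{21}\eps\mp\Xi$, $p\le p_1$, we have $s\gtrsim\eps^{1/2}$ and $D_\tau\Psi=(W-W_H)\cdot\nb\Psi$. If $p\ge p_0$, then $|\nb\Psi|\lesssim p$, and \eqref{layer} gives $|D_\tau\Psi|\lesssim\eps^{1.01}|\log\eps|$. If $p\le p_0$, we use \eqref{crude} together with $|\Psi_x|\lesssim s^2$ and $|s\Psi_s|\lesssim|\Psi|+s^4$. This gives $|D_\tau\Psi|\lesssim_{C_1}\eps^{1.02}$ for $\rho\le2$. For $\rho\ge2$ we have $s^2\lesssim\eps$, and it gives $|D_\tau\Psi|\lesssim_{C_1}\eps^{1.2}$. On the other hand, $W_H^s/s=3x\rho^{-5}<0$, and $W_H^x\le-7/4$ for $\rho\ge2$. Hence $D_\tau\Xi\gtrsim\eps^{1.004}$ for $\rho\le2$, and $D_\tau\Xi\gtrsim\eps^{1.195}$ for $\rho\ge2$. In both ranges $D_\tau\Xi$ dominates $|D_\tau\Psi|+|\eps'|$.

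On the cone $p=p_1$, the front faces lie at $\Psi=-\frac8{21}\eps+O(\eps^{1.01})$, while $\Xi\ge\eps^{1.004}$. So at this junction the rear part of $\cU^-$ is narrower than its front part, and the rear part of $\cU^+$ is wider. Since $p$ decreases along the flow, the two conical faces are crossed in the required directions. Finally, $W^x\le-1$ on the plane $x=-L$, and $L'=o(1)$.

\medskip\noindent\emph{Step 5: conclusion.} For $\nu=0$, Step 4 proves (iii). For $\nu>0$, apply the Feynman--Kac formula to \eqref{xi} in $\R^5$, stopping the paths at $r=r_*/2$. It expresses $\xi$ as an average of $(1+O(\nu))\xi_0$ over backward paths.

By \eqref{powers}, the condition $\kappa\le\eps^{3.1}$ implies $\kappa\le\nu^c$, and the interval has length at most $\nu^{-C}$ in $\tau$. So outside an event of probability $O(\nu^\infty)$, the noise moves a path by at most $\kappa^{0.49}\le\eps^{1.51}$ on every $\tau$-interval of length one. Replace the noise by its piecewise linear interpolation. Since $W$ is log-Lipschitz near the faces of $\cU^\pm$, the path is then within $o(\eps^{3/2})$ of a trajectory of $W+O(\eps^{3/2})$ there.

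By Step 4, such a trajectory that ends in $\cU^-$ started in $\cU^-$. One that ends in $\{x>-L\}\setminus\cU^+$ started outside the support of $\xi_0$. This proves (iii). The inequalities of Step 4 are strict, so they persist for a short time beyond any interval on which (i)--(iii) hold. The bootstrap closes, and (i) is the assertion of Proposition \ref{key2}. \qed

\end{document}
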